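\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\Qbar{\overline{\Q}}
\def\OL{\mathcal{O}}
\def\X{\mathcal{X}}
\def\Lg{\mathcal{L}}
\def\Ahat{\widehat{A}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\Pic{\mathrm{Pic}}
\def\Br{\mathrm{Br}}
\def\Spec{\operatorname{Spec}}
\def\ord{\operatorname{ord}}
\def\rank{\operatorname{rank}}
\def\Remarks{\medskip\noindent\textbf{Remarks}:\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hyp}{Hypothesis $\mathbf{L}_p$}

\begin{document}

\title{Free Quotients of Absolute Galois Groups of Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
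Let $K$ be a number field. In this paper, we study the Galois extensions of $K$
whose group is free. Free pro-$2$ groups of every finite rank occur for suitable
$K$. We prove that a non-abelian free \emph{profinite} group never occurs, so that
the absolute Galois group of $\Q$ is not large. The reason is that every
non-abelian free pro-$2$ extension of $K$ has an open decomposition group at some
place above $2$. The same method proves the relative Hom-form of the anabelian
conjecture for rings of $S$-integers over $\Z[1/p]$, for any single prime $p$.
All of these results assume the algebraic independence of $p$-adic logarithms of
algebraic numbers, a proof of which has recently been announced by OpenAI.
\end{abstract}

\section{Introduction}

Let $K$ be a number field with $r_1$ real and $r_2$ complex places, let $G_K$ be
its absolute Galois group, and let $p$ be a prime.

Every finite group is a Galois group over some number field. Is the same true of
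every finitely generated profinite group? The free profinite group
$\widehat{F}_2$ of rank two has open free subgroups of arbitrarily large rank. The
question is therefore whether some open subgroup of $G_{\Q}$ maps onto
$\widehat{F}_2$, or, in the language of group theory, whether $G_\Q$ is
\emph{large}.

For pro-$2$ groups the answer is yes. If $m \ge 2$, the maximal pro-$2$ extension
of $\Q(\mu_{2^m})$ unramified outside $2$ has a free pro-$2$ Galois group of rank
$2^{m-2}+1$ (see~\cite{MN}). In general, let $\rho_p(K)$ denote the largest rank
of a free pro-$p$ quotient of $G_K$. The problem of determining $\rho_p(K)$ was
taken up by Yamagishi~\cite{Yam}. Leopoldt's conjecture gives
$\rho_p(K) \le r_2+1$, and Yamagishi used the free product decompositions of
Wingberg~\cite{Win} to find fields for which the inequality is strict. Lannuzel
and Nguyen Quang Do~\cite{LN} related the case of equality to Greenberg's
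conjectures, and Lannuzel~\cite{Lan} expressed the difference $r_2+1-\rho_p(K)$ in
terms of Iwasawa modules. The bound $r_2+1$ grows with the degree at the rate
prescribed by Schreier's formula, so it does not exclude $\widehat{F}_2$ over any
field with a complex place. We know of no earlier result that decides whether
$G_\Q$ is large.

We use one result from transcendence theory. Let $\log$ denote the $p$-adic
logarithm, with $\log p = 0$.

\begin{hyp} Let $a_1,\ldots,a_s \in \Qbar_p^{\times}$ be algebraic over $\Q$. If
$\log a_1, \ldots, \log a_s$ are linearly independent over $\Q$, then they are
algebraically independent over $\Q$.
\end{hyp}

This is the weak $p$-adic Schanuel conjecture~\cite[Conjecture~3.10]{CM}. A proof
for all $p$ has been announced by OpenAI~\cite[Theorem~1.1]{OAIlog}; we take the
statement from~\cite[\S 3]{ShiP}. That proof is very recent and we have not
checked it, so we name the hypothesis in each result that depends on it. We use no
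other unproved statement.

A first example shows how far $\rho_p(K)$ can be from $r_2+1$.

\begin{theorem}\label{thm:split} Assume $\mathbf{L}_2$. If $2$ splits completely
in $K$, then $\rho_2(K) = 1$.
\end{theorem}

Our main result answers the question above.

\begin{theorem}\label{thm:main} Assume $\mathbf{L}_2$. Then no number field has a
Galois extension whose group is a non-abelian free profinite group. More
precisely, if $\ell$ is an odd prime, the free pro-$\{2,\ell\}$ group of rank two
is not a Galois group over any number field.
\end{theorem}

\Remarks
\begin{enumerate}
\item No restriction is placed on the ramification.
\item The theorem also excludes non-abelian free prosolvable groups, and the
profinite completion of any group in which a subgroup of finite index maps onto a
non-abelian free group. Thus neither the profinite completion of
$\mathrm{SL}_2(\Z)$ nor the \'etale fundamental group of a hyperbolic curve over
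$\mathbf{C}$ is a Galois group over a number field.
\end{enumerate}

Both theorems follow from a statement about free pro-$p$ extensions. For a place
$v|p$ of $K$, write $d_v = [K_v:\Q_p]$, and put
$$\delta_p(K) = \sum_{v | p, \ \mu_p \subset K_v} d_v.$$

\begin{theorem}\label{thm:prop} Assume $\mathbf{L}_p$. Let $\phi: G_K \to F$ be a
continuous surjection onto a free pro-$p$ group of rank $n \ge 2$. Then either:
\begin{enumerate}
\item the decomposition group of some place above $p$ has open image in $F$, or
\item $\phi$ extends to $G_{K_0}$ for a subfield $K_0 \subseteq K$ such that
$$n - 1 \le r_2(K_0) - \tfrac{1}{2}\, \delta_p(K_0).$$
\end{enumerate}
\end{theorem}

Since $\delta_2(K_0) = [K_0:\Q]$, the second case cannot occur when $p = 2$. This
replaces the global degree by a single local degree in the bound for the rank.

\begin{corollary}\label{cor:rank} Assume $\mathbf{L}_2$. For every number field
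$K$,
$$\rho_2(K) \le 1 + \tfrac{1}{2} \max_{v | 2}\, [K_v:\Q_2].$$
\end{corollary}

Equality holds for the fields $\Q(\mu_{2^m})$ with $m \ge 2$.
Theorem~\ref{thm:split} is the case in which all the local degrees are one.

\medskip

The method also applies to certain quotients that are not free. Let $T$ be a set
of places of a number field $L$, let $L_T$ be the maximal extension of $L$
unramified outside $T$, and put $G_{L,T} = \Gal(L_T/L)$. Uchida~\cite{Uch}
conjectured that open homomorphisms between Galois groups of solvably closed
extensions of number fields come from field embeddings. Hoshi~\cite{Hos} proved
this for homomorphisms that respect the cyclotomic character, and a proof in
general is given in~\cite{OAIhom}. Much less is known about $G_{L,T}$. Shimizu's
theorem on isomorphisms~\cite{ShiR} requires sets of positive density, while
Ivanov's results for finite sets~\cite{Iva} concern the reconstruction of
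decomposition groups. In the next theorem $T$ may consist only of the places above
$p$ and $\infty$. Let $k = \Q(\mu_{2p})$, and let $k_\infty$ be the compositum of
the $\Z_p$-extensions of $k$.

\begin{theorem}\label{thm:hom} Assume $\mathbf{L}_p$. Let $K, L \subset \Qbar$ be
number fields, and let $T$ be a set of places of $L$ containing those above $p$
and $\infty$. Let $\phi: G_K \to G_{L,T}$ be a continuous open homomorphism such
that $g$ and $\phi(g)$ have the same restriction to $k_\infty$ for all
$g \in G_K$. Then there is a unique embedding $j: L_T \to \Qbar$ such that
$g \circ j = j \circ \phi(g)$ for all $g \in G_K$.
\end{theorem}

The condition on $k_\infty$ holds whenever $\phi$ commutes with the projections to
$\pi_1(\Spec \Z[1/p])$. Hence the theorem contains the Hom-form of the anabelian
conjecture for arithmetic curves relative to $\Z[1/p]$ (see
section~\ref{sub:curves}).

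\medskip

Here is the idea of the proof of Theorem~\ref{thm:prop} when $p=2$. For each
non-trivial character $\chi$ of $F$ of finite order, the classes in $H^1(F,\chi)$
give global classes that are locally confined to subspaces of about half the
dimension. They are also orthogonal to the global units. If the units were in
general position with respect to the local subspaces, no such class could be
non-zero. Calegari and Mazur~\cite[\S 3]{CM} formulated a general position
property of this kind for local subspaces defined over $\Qbar$, and related it to
$\mathbf{L}_p$. Our subspaces are unknown and may be transcendental, so we can say
nothing about any one $\chi$. However, they depend only on the restrictions of
$\chi$ to the decomposition groups. If no decomposition group is open, there are
far fewer such restrictions than characters, and a count of transcendence degrees
gives general position for almost all $\chi$.

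The paper is organized as follows. Section~\ref{sec:weights} describes additive
characters in terms of units. Section~\ref{sec:generic} proves the general
position result. In section~\ref{sec:descent} we descend a homomorphism to a field
over which that result applies. Section~\ref{sec:free} treats free quotients, and
section~\ref{sec:hom} proves Theorem~\ref{thm:hom}. Section~\ref{sec:comp}
records some consequences and some questions that we do not answer.

\section{Additive Characters and Units}\label{sec:weights}

\subsection{Notation}

Put $E = \Qbar_p$, with valuation $\ord$, and fix an inclusion $\Qbar \subset E$.
All number fields are subfields of $\Qbar$. An element $\sigma \in G_\Q$ is then
an embedding $\Qbar \to E$, and so induces a place of $\Qbar$ above $p$.
Homomorphisms of profinite groups are always continuous.

For a profinite group $G$, let $X(G) = \Hom(G,\Q_p) \otimes_{\Q_p} E$. Restriction
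to an open subgroup is injective on $X(G)$. Put
$$\X = \varinjlim_M X(G_M),$$
where $M$ runs over all number fields. The group $G_\Q$ acts on $\X$ by
$(gc)(h) = c(g^{-1}hg)$, and inflation-restriction gives $\X^{G_M} = X(G_M)$. For
a character $\chi: G_K \to \Qbar^\times$ of finite order, let $\X(K,\chi)$ be the
subspace of $\X$ on which $G_K$ acts through $\chi$. The \emph{stabilizer} of a
subspace of $\X$ will always mean its pointwise stabilizer in $G_\Q$.

\subsection{Weights}

Let $x|p$ be a place of $\Qbar$, let $D$ be an open subgroup of its decomposition
group in $G_\Q$, and let $\kappa/\Q_p$ be the corresponding local field. The
elements $\sigma \in G_\Q$ that induce $x$ give all the $\Q_p$-embeddings
$\kappa \to E$. By local class field theory, an element $c \in X(D)$ is determined
by the homomorphism it induces on $\kappa^\times$, and this can be written
uniquely as
$$y \longmapsto \sum_{\sigma: \kappa \to E}
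\big( w_\sigma(c) \log \sigma y + b_\sigma(c) \ord \sigma y \big),$$
with $b_\sigma(c)$ the same for all these $\sigma$. We call the $w_\sigma(c)$ the
\textbf{weights} of $c$; compare the infinitesimal Hodge--Tate weights
of~\cite[\S 2.3]{CM}. We call the $w_\sigma(c)$ and $b_\sigma(c)$ together the
\textbf{coordinates} of $c$. Restriction corresponds to composition with the norm,
so the coordinates do not change when $D$ shrinks. Thus $w_\sigma$ and $b_\sigma$
are linear forms on $\X$ for each $\sigma \in G_\Q$, and by transport of structure
\begin{equation}\label{eq:action}
w_\sigma(gc) = w_{\sigma g}(c), \qquad b_\sigma(gc) = b_{\sigma g}(c).
\end{equation}

An element of $X(G_M)$ is unramified outside $p$ and trivial at the infinite
places. Global class field theory and the finiteness of the class number therefore
give two descriptions of $X(G_M)$, in which $\sigma$ runs over the embeddings of
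$M$ in $E$.
\begin{enumerate}
\item[(a)] The weights identify $X(G_M)$ with the space of vectors $(w_\sigma)$
such that $\sum_\sigma w_\sigma \log \sigma u = 0$ for all $u \in \OL_M^\times$.
\item[(b)] The coordinates identify $X(G_M)$ with the space of vectors
$(w_\sigma,b_\sigma)$ such that $b_\sigma$ depends only on the place induced by
$\sigma$, and $\sum_\sigma (w_\sigma \log \sigma u + b_\sigma \ord \sigma u) = 0$
for all $u \in \OL_M[1/p]^\times$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:dim}
r_2(M) + 1 \le \dim X(G_M) \le [M:\Q].
\end{equation}

\begin{lemma}\label{lem:stab} If $M$ is totally complex, the stabilizer of
$X(G_M)$ is $G_M$.
\end{lemma}

\begin{proof} The stabilizer is $G_{M_0}$ for some subfield $M_0 \subseteq M$, and
$X(G_{M_0}) = X(G_M)$. By~(\ref{eq:dim}) we have $[M_0:\Q] > [M:\Q]/2$, and so
$M_0 = M$.
\end{proof}

\subsection{The matrix of units}\label{sub:matrix}

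Consider the $\Qbar[G_\Q]$-module
$$Y = (\Qbar^\times/p^{\Z}) \otimes_\Z \Qbar.$$
It is a direct sum of irreducible Artin representations, and the logarithm extends
to a $\Qbar$-linear map $\log: Y \to E$. For an Artin representation $V$ of $G_\Q$
over $\Qbar$, let $Y[V]$ be the sum of the isotypic components of $Y$ belonging to
the irreducible constituents of $V$. Let $\Lg(V)$ be the subfield of $E$ generated
by $\Qbar$ and $\log Y[V]$. We write
$$V_{K,\chi} = \Ind_{G_K}^{G_\Q} \chi^{-1}.$$
If $G_K$ acts on $u \in Y$ through $\chi^{-1}$, then all the conjugates of $u$ lie
in $Y[V_{K,\chi}]$.

Let $d = [K:\Q]$ and $e = r_1+r_2$. For each place $v|p$ of $K$, fix a place
$\overline{v}$ of $\Qbar$ above $v$, with decomposition group $D_v \subset G_K$.
Choose representatives $\sigma_1,\ldots,\sigma_d$ for $G_\Q/G_K$ such that each
$\sigma_i$ induces one of the places $\overline{v}$. Exactly $d_v$ of them induce
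$\overline{v}$, and accordingly we write $E^d = \bigoplus_{v|p} E^{d_v}$. For each
open subgroup $D \subseteq D_v$, the weights at these $d_v$ embeddings define a
linear map
$$\alpha_v: X(D) \longrightarrow E^{d_v}.$$
Together these give $\alpha: \X \to E^d$. By~(\ref{eq:action}) and (a), the map
$\alpha$ is injective on $\X(K,\chi)$.

\begin{definition} Let $W_\chi = \alpha(\X(K,\chi)) \subseteq E^d$.
\end{definition}

\begin{lemma}\label{lem:matrix} Let $\chi \ne 1$ be a character of $G_K$ of finite
order which is trivial at the real places.
\begin{enumerate}
\item $W_\chi$ is the kernel of an $e \times d$ matrix $(\log y_{ji})$ with
$y_{ji} \in Y[V_{K,\chi}]$. In particular, $\dim \X(K,\chi) \ge r_2$.
\item If $V_{K,\chi}$ is irreducible, the $y_{ji}$ are linearly independent over
$\Qbar$.
\item $\X(K,\chi)$ has a basis whose coordinates all lie in $\Lg(V_{K,\chi})$.
\end{enumerate}
\end{lemma}

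\begin{proof} Let $M/K$ be the extension cut out by $\chi$. The infinite places
split completely in $M$. By the equivariant form of Dirichlet's theorem, the
$\chi^{-1}$-eigenspace of $\OL_M^\times \otimes \Qbar \subset Y$ has a basis
$u_1,\ldots,u_e$ with $e$ elements. Put $y_{ji} = \sigma_i u_j$.

Let $(w_\sigma)$ be a vector with $w_{\sigma g} = \chi(g) w_\sigma$ for all
$g \in G_K$. The linear form $u \mapsto \sum_\sigma w_\sigma \log \sigma u$
vanishes on every other eigenspace of the units, and its value on $u_j$ is
$[M:K] \sum_i w_{\sigma_i} \log y_{ji}$. Part one now follows from (a).

Each $u_j$ defines a $G_\Q$-map $V_{K,\chi} \to Y$ sending $\sigma_i \otimes 1$ to
$y_{ji}$, and these $e$ maps are linearly independent. If $V_{K,\chi}$ is
irreducible, Schur's lemma shows that they give an injection
$V_{K,\chi}^{\oplus e} \to Y$. This proves part two.

For part three, use (b). The conditions for $(w_\sigma,b_\sigma)$ to be a
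$\chi$-eigenvector are linear equations over $\Qbar$. Given these, the equations
of (b) need only be imposed for $u$ in the $\chi^{-1}$-eigenspace of
$\OL_M[1/p]^\times \otimes \Qbar$, and their coefficients then lie in
$\Lg(V_{K,\chi})$.
\end{proof}

\section{General Position in Abelian Towers}\label{sec:generic}

\subsection{Primitive towers}

Let $A \simeq \Z_p^r$ with $r \ge 1$. Let $\Ahat_m$ be the group of
$\Qbar^\times$-valued characters of $A/p^mA$, which has order $p^{rm}$. We say
that a property holds for \textbf{almost all} $\chi$ if the proportion of
$\chi \in \Ahat_m$ for which it holds tends to one as $m \to \infty$. Given a
surjection $\pi: G_K \to A$, we regard $\chi$ as a character of $G_K$. It is
trivial at the real places, because $A$ has no torsion.

\begin{definition} The surjection $\pi: G_K \to A$ is \textbf{primitive} if the
stabilizer of $\pi^* X(A)$ is $G_K$.
\end{definition}

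\begin{lemma}\label{lem:mackey} Let $\pi: G_K \to A$ and $\pi': G_L \to A$ be
surjections.
\begin{enumerate}
\item If $\pi$ is primitive, then $V_{K,\chi}$ is irreducible for almost all
$\chi$.
\item Suppose that there is no $\gamma \in G_\Q$ such that
$\pi^* c = \gamma \, \pi'^* c$ for all $c \in X(A)$. Then, for almost all $\chi$,
the representations $V_{K,\chi}$ and $V_{L,\chi}$ have no common constituent.
\item A given irreducible representation occurs in $V_{L,\chi}$ for at most
$[L:\Q]$ characters $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof} For $\gamma \in G_\Q$, consider the homomorphism
$$f_\gamma: G_K \cap \gamma G_L \gamma^{-1} \longrightarrow A, \qquad
h \longmapsto \pi(h) - \pi'(\gamma^{-1} h \gamma).$$
By Mackey's formula, $\dim \Hom_{G_\Q}(V_{K,\chi},V_{L,\chi})$ is the number of
double cosets $G_K \gamma G_L$ for which $\chi \circ f_\gamma = 1$. There are
finitely many double cosets. If $f_\gamma \ne 0$, its image is infinite, and so
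$\chi \circ f_\gamma \ne 1$ for almost all $\chi$. Moreover, $f_\gamma = 0$ if and
only if $\pi^* c = \gamma\, \pi'^* c$ for all $c \in X(A)$. This proves part two,
and also part one on taking $\pi' = \pi$. Finally, an irreducible constituent of
$V_{L,\chi}$ has dimension at most $[L:\Q]$, and its restriction to $G_L$ contains
$\chi^{-1}$.
\end{proof}

\subsection{Subspaces with few parameters}

\begin{lemma}\label{lem:exchange} Let $B \subset E$ be algebraically independent
over $\Qbar$, and let $C \subset E$ be an extension of $\Qbar$ of finite
transcendence degree $\tau$. After at most $\tau$ of its elements are removed, $B$
is algebraically independent over $C$.
\end{lemma}

\begin{proof} Let $B_1$ be a maximal subset of $B$ that is algebraically
independent over $C$. Suppose that $B \smallsetminus B_1$ contains $\tau+1$
elements. They are algebraic over $C(B_2)$ for some finite $B_2 \subseteq B_1$.
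Then $C(B_2)$ has transcendence degree at least $|B_2| + \tau + 1$ over $\Qbar$,
which is impossible.
\end{proof}

The following proposition is the only place where $\mathbf{L}_p$ is used.

\begin{proposition}\label{prop:generic} Assume $\mathbf{L}_p$, and let
$\pi: G_K \to A$ be primitive. For each $m$, let $C_m \subset E$ be an extension
of $\Qbar$ of transcendence degree $o(p^{rm})$. For each $\chi \in \Ahat_m$, let
$V'_\chi$ be an Artin representation, possibly zero, and let
$Z_\chi \subseteq E^d$ be a subspace defined over the compositum
$C_m \Lg(V'_\chi)$. Suppose that:
\begin{enumerate}
\item for almost all $\chi$, the representations $V'_\chi$ and $V_{K,\chi}$ have
no common constituent;
\item the number of $\chi \in \Ahat_m$ for which $V'_\chi$ contains a given
irreducible representation is bounded, independently of $m$ and of the
representation.
\end{enumerate}
Then, for almost all $\chi$,
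$$\dim (W_\chi \cap Z_\chi) = \max(0, \ \dim Z_\chi - r_1 - r_2).$$
\end{proposition}

\begin{proof} The logarithm is injective on $(\Qbar^\times/p^\Z) \otimes \Q$, so
by $\mathbf{L}_p$ it takes a $\Q$-basis of this space to a family that is
algebraically independent over $\Qbar$. By a linear change of variables, the same
is true of any $\Qbar$-basis of $Y$. Choose a basis that is a union of bases of
the isotypic components. By Lemma~\ref{lem:exchange}, we may remove $o(p^{rm})$ of
its elements so that the logarithms of the others are algebraically independent
over $C_m$. Call an irreducible representation \emph{bad} if an element has been
removed from its component.

By Lemma~\ref{lem:mackey} and our two hypotheses, almost all $\chi$ have the
following properties: $\chi \ne 1$; the representation $V_{K,\chi}$ is irreducible
and does not occur in $V'_\chi$; and neither $V_{K,\chi}$ nor $V'_\chi$ has a bad
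constituent. For such a $\chi$, the logarithms of any linearly independent
elements of $Y[V_{K,\chi}]$ are algebraically independent over $C_m\Lg(V'_\chi)$.
By Lemma~\ref{lem:matrix}, the space $W_\chi$ is therefore the kernel of an
$e \times d$ matrix whose entries are algebraically independent over a field of
definition of $Z_\chi$. The restriction of such a matrix to $Z_\chi$ has the
largest possible rank, namely $\min(e,\dim Z_\chi)$.
\end{proof}

\subsection{Local characters}\label{sub:local}

We shall use the following notation in both applications. For $v|p$, let $D_{v,m}$
be the kernel of $D_v \to A/p^mA$, and put $e_{v,m} = [D_v:D_{v,m}]$. Then
$D_{v,m}$ is the absolute Galois group of a field of degree $d_v e_{v,m}$ over
$\Q_p$. Write $\chi_v$ for the restriction of $\chi$ to $D_v$. We note three facts.
\begin{itemize}
\item As $\chi$ runs over $\Ahat_m$, the character $\chi_v$ runs over the
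$e_{v,m}$ characters of $D_v/D_{v,m}$, each equally often.
\item If $\pi(D_v)$ is not open in $A$, then $e_{v,m} \le p^{(r-1)m}$.
\item If $\pi(D_v) \ne 0$, then $e_{v,m} \to \infty$.
\end{itemize}

\section{Descending Homomorphisms}\label{sec:descent}

Proposition~\ref{prop:generic} requires a primitive tower. The next lemma produces
one after a change of base field.

\begin{lemma}\label{lem:descent} Let $\phi: G_K \to Q$ be a surjection of
profinite groups. Suppose that $Q/U$ acts faithfully on $X(U)$ for all
sufficiently small open normal subgroups $U$ of $Q$. Let $N$ be the stabilizer of
$\bigcup_U \phi^* X(U)$. Then:
\begin{enumerate}
\item There is a subfield $K_0 \subseteq K$ with $G_{K_0} = G_K N$, and $\phi$
extends to a surjection $\phi_0: G_{K_0} \to Q$ with kernel $N$.
\item For all sufficiently small $U$, the stabilizer of $\phi^* X(U)$ is
$\phi_0^{-1}(U)$.
\end{enumerate}
\end{lemma}

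\begin{proof} Let $N_U$ be the stabilizer of $\phi^* X(U)$. It is an open subgroup
of $G_\Q$ normalized by $G_K$, and by hypothesis $N_U \cap G_K = \phi^{-1}(U)$ for
small $U$. The groups $N_U$ decrease with $U$, and their intersection is $N$. So
$G_K$ normalizes $N$, and $N \cap G_K = \ker \phi$. Hence $G_K N$ is an open
subgroup of $G_\Q$ with $G_KN/N = Q$, which proves part one. By compactness,
$N_U \subseteq G_K N$ for small $U$. For such $U$ we have
$N_U = (N_U \cap G_K) N = \phi_0^{-1}(U)$.
\end{proof}

A decomposition group in $G_K$ is open in the corresponding decomposition group in
$G_{K_0}$. So one has open image in $Q$ if and only if the other does.

\begin{lemma}\label{lem:small} Let $\phi: G_K \to Q$ be a surjection such that
$\phi(D_v)$ is not open for any $v|p$. For an open normal subgroup $U$ of $Q$, let
$K_U$ be the fixed field of $\phi^{-1}(U)$, and let $A_U$ be the maximal
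torsion-free abelian pro-$p$ quotient of $U$. Suppose that
$\rank A_U \ge 1 + \frac{1}{2}[Q:U]$ for all sufficiently small $U$. Then, for all
sufficiently small $U$, no decomposition group of $G_{K_U}$ above $p$ has open
image in $A_U$.
\end{lemma}

\begin{proof} Put $i_v = [Q:U\phi(D_v)]$. For small $U$ we have $i_v > 2d_v$ for
all $v|p$. A place of $K_U$ above $v$ has degree $d_v[Q:U]/i_v$ over $\Q_p$. By
local class field theory, the image of its decomposition group in $A_U$ has rank
at most $1 + d_v[Q:U]/i_v$, which is less than $\rank A_U$.
\end{proof}

\section{Free Quotients}\label{sec:free}

\subsection{Free quotients of local Galois groups}

For a finite extension $\kappa/\Q_p$, put $\theta(\kappa) = 1/2$ if
$\mu_p \subset \kappa$, and $\theta(\kappa) = 1$ otherwise. The following bound is
well known (compare~\cite{Yam}).

\begin{lemma}\label{lem:localfree} A free pro-$p$ quotient $H$ of $G_\kappa$ has
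rank at most $\theta(\kappa) [\kappa:\Q_p] + 1$.
\end{lemma}

\begin{proof} The space $H^1(H,\F_p)$ injects into $H^1(G_\kappa,\F_p)$. If
$\mu_p \not\subset \kappa$, the latter has dimension $[\kappa:\Q_p]+1$. Otherwise
it has dimension $[\kappa:\Q_p]+2$, and the cup product on it is a perfect
pairing~\cite[Ch.~VII]{NSW}. In this case $H^1(H,\F_p)$ is totally isotropic,
because $H^2(H,\F_p) = 0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:prop}}

Suppose that no decomposition group above $p$ has open image in $F$. Recall that
every closed subgroup of $F$ is free, and that an open subgroup $U$ has rank
$1 + (n-1)[F:U]$.

We first reduce to a primitive tower. Let $U$ be open and normal, and let $U'/U$
be the kernel of the action of $F/U$ on $X(U)$. Then $X(U') = X(U)$, so $U' = U$
by the rank formula. Thus Lemma~\ref{lem:descent} applies. We replace $K$ and
$\phi$ by $K_0$ and $\phi_0$, and it remains to prove that
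\begin{equation}\label{eq:goal}
n - 1 \le r_2(K) - \tfrac{1}{2}\delta_p(K).
\end{equation}

Suppose we replace $F$ by an open normal subgroup $U$, and $K$ by $K_U$. The real
places split completely in $K_U$, since $F$ has no torsion. A completion of $K_U$
contains $\mu_p$ if and only if the completion of $K$ below it does, since $K_U/K$
is a $p$-extension. So both sides of~(\ref{eq:goal}) are multiplied by $[F:U]$,
and we are free to make this replacement. Write $A = F^{\mathrm{ab}} \simeq \Z_p^n$,
and let $\pi: G_K \to A$ be induced by $\phi$. By taking $U$ small enough, we may
assume that:
\begin{enumerate}
\item[(i)] $\pi$ is primitive;
\item[(ii)] $\pi(D_v)$ is not open in $A$ for any $v|p$;
\item[(iii)] for each $v|p$, either $\phi(D_v) = 1$ or $\pi(D_v) \ne 0$.
\end{enumerate}
Here (i) comes from Lemma~\ref{lem:descent} and (ii) from Lemma~\ref{lem:small}.
To arrange (iii), let $g \ne 1$ lie in $\phi(D_v)$. Choose an open normal subgroup
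$U_0$ not containing $g$, and let $U_1$ be generated by $U_0$ and $g$. The image of
$g$ in $U_1^{\mathrm{ab}}$ is non-zero, and so has infinite order. Hence, for any
open normal $U \subseteq U_0$, a power of $g$ lies in $U$ and has non-zero image in
$U^{\mathrm{ab}}$. The same is true of the conjugates of $g$, and this accounts for
all the places of $K_U$ above $v$.

\medskip

We now define the local subspaces. In the notation of section~\ref{sub:local}, put
$H_{v,m} = \phi(D_{v,m})$. The finite abelian group $D_v/D_{v,m}$ acts on the
subspace $X(H_{v,m})$ of $X(D_{v,m})$. For each character $\psi$ of this group,
let $T_{v,\psi}$ be the $\psi$-eigenspace. For $\chi \in \Ahat_m$, put
$$Z_\chi = \bigoplus_{v|p} \alpha_v(T_{v,\chi_v}) \subseteq E^d.$$
Choose a basis for each of the subspaces $\alpha_v(T_{v,\psi}) \subseteq E^{d_v}$,
and let $C_m$ be generated over $\Qbar$ by the entries of all these vectors. Every
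$Z_\chi$ is defined over $C_m$. By (ii), the transcendence degree of $C_m$ is at
most
$$\sum_{v|p} d_v^2 \, e_{v,m} = O(p^{(n-1)m}).$$
So Proposition~\ref{prop:generic} applies, with $V'_\chi = 0$.

Let $F_m$ be the kernel of $F \to A/p^mA$, and let $\chi \ne 1$. The
$\chi$-eigenspace of $X(F_m)$ is $H^1(F,E(\chi^{-1}))$. It has dimension $n-1$,
because a cocycle may take arbitrary values on the $n$ free generators and the
coboundaries form a line. The map $\phi^*$ embeds this eigenspace in $\X(K,\chi)$,
and its elements restrict on $D_{v,m}$ to elements of $T_{v,\chi_v}$. Therefore
$\dim(W_\chi \cap Z_\chi) \ge n-1 > 0$. By Proposition~\ref{prop:generic},
\begin{equation}\label{eq:lower}
\dim Z_\chi \ge r_1 + r_2 + n - 1 \quad \text{for almost all } \chi.
\end{equation}

On the other hand, the mean of $\dim T_{v,\chi_v}$ over $\chi \in \Ahat_m$ is
$\dim X(H_{v,m})/e_{v,m}$. It is zero if $\phi(D_v) = 1$. Otherwise
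$e_{v,m} \to \infty$ by (iii), and Lemma~\ref{lem:localfree} applied to the free
group $H_{v,m}$ shows that the mean is at most $\theta(K_v) d_v + 1/e_{v,m}$. So
the mean of $\dim Z_\chi$ is at most $d - \frac{1}{2}\delta_p(K) + o(1)$. Comparing
with~(\ref{eq:lower}) and letting $m \to \infty$, we obtain
$$r_1 + r_2 + n - 1 \le d - \tfrac{1}{2}\delta_p(K).$$
Since $d = r_1 + 2r_2$, this is~(\ref{eq:goal}). \qed

\subsection{Proof of Corollary~\ref{cor:rank} and Theorem~\ref{thm:split}}

Let $F$ be a free pro-$2$ quotient of $G_K$. Its rank $n$ is finite
by~(\ref{eq:dim}), and we may assume that $n \ge 2$. For every number field $K_0$
we have $\delta_2(K_0) = [K_0:\Q] \ge 2r_2(K_0)$. By Theorem~\ref{thm:prop}, the
image of $D_v$ is therefore open in $F$ for some $v|2$. This image is free of rank
at least $n$, so $n \le 1 + d_v/2$ by Lemma~\ref{lem:localfree}. This proves the
corollary. If $2$ splits completely in $K$, it gives $\rho_2(K) \le 1$, and the
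cyclotomic $\Z_2$-extension gives equality. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Phi$ be the free pro-$\{2,\ell\}$ group of rank two. It is a quotient of
every non-abelian free profinite group. Suppose that $G_K$ maps onto $\Phi$.

Let $\Gamma$ be the group of upper unitriangular $3 \times 3$ matrices over
$\Z/\ell^m\Z$. It has two generators, order $\ell^{3m}$, and exponent $\ell^m$.
Choose a surjection $\Phi \to \Gamma$, with kernel $R$, and let $M/K$ be the
resulting extension with group $\Gamma$. By Schreier's
formula~\cite[Theorem~3.6.2]{RZ}, the group $R$ is free pro-$\{2,\ell\}$ of rank
$\ell^{3m}+1$. Passing to its maximal pro-$2$ quotient, we find that
$$\rho_2(M) \ge \ell^{3m} + 1.$$

As $\Gamma$ has odd order, the places above $2$ are at most tamely ramified in
$M/K$. Their decomposition groups in $\Gamma$ are therefore metacyclic, and so
have order at most $\ell^{2m}$. By Corollary~\ref{cor:rank},
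$$\rho_2(M) \le \tfrac{1}{2} [K:\Q]\, \ell^{2m} + 1.$$
These inequalities are incompatible once $2\ell^m > [K:\Q]$. \qed

\section{Open Homomorphisms to $G_{L,T}$}\label{sec:hom}

In this section $T$ contains the places above $p$ and $\infty$. We call a
homomorphism of Galois groups \textbf{cyclotomic} if it respects the $p$-adic
cyclotomic characters. We need two local results. The first excludes open
decomposition groups, and the second takes the place of
Lemma~\ref{lem:localfree}.

\subsection{Local groups have infinite index}

\begin{lemma}\label{lem:notopen} Let $\kappa/\Q_p$ be finite. No cyclotomic
homomorphism $G_\kappa \to G_{L,T}$ is open.
\end{lemma}

\begin{proof} Suppose that one is. After enlarging $\kappa$, and enlarging $L$
inside $L_T$, we may assume that it is surjective and that $\mu_{2p} \subset L$.
Put $k_m = \Q(\mu_{p^m})$, so that $L \cap \Q(\mu_{p^\infty}) = k_a$ for some $a$.
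Let $J_m$ be the prime-to-$p$ part of the class group of $k_m$, and let $k'_m/k_m$
be the corresponding class field. For $m \ge a$, the group
$B_m = \Gal(k'_mL/k_mL)$ is a subgroup of $J_m$ of index at most $[L:\Q]$. It is
stable under the $p$-group $\Delta = \Gal(k_mL/L) = \Gal(k_m/k_a)$.

Our surjection makes $\Gal(k'_mL/L)$ the Galois group of an extension of $\kappa$,
in which the fixed field of $B_m$ is $\kappa(\mu_{p^m})$. Let $I_m$ be the inertia
subgroup of $B_m$. Since $B_m$ is abelian of order prime to $p$, the group $I_m$
is a quotient of the multiplicative group of the residue field of
$\kappa(\mu_{p^m})$. The order of this field is bounded independently of $m$. Moreover,
$\Delta$ acts trivially on $B_m/I_m$, because the corresponding extension of
$\kappa(\mu_{p^m})$ is unramified and hence abelian over $\kappa$. Taking
$\Delta$-invariants is exact on modules of order prime to $p$, and
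$J_m^\Delta \simeq J_a$. Hence $|B_m| \le |I_m| \cdot |J_a|$, and so $|J_m|$ is
bounded.

However, the logarithm of the class number of $k_m$ is at least a positive
constant times $mp^m$ for large $m$, while the logarithm of its $p$-part is
$O(p^m)$~\cite[Theorems~4.20 and~13.13]{Was}. This is a contradiction.
\end{proof}

\subsection{An orthogonality relation}\label{sub:orth}

Suppose that $\mu_{2p} \subset L$. Let $S$ be the set of places above $p$ and
$\infty$, and let $P$ be the maximal pro-$p$ quotient of $G_{L,S}$. For a closed
subgroup $H \subseteq P$, let $L_H$ be its fixed field. Let $\Sigma(H)$ be the set
of places $x|p$ of $\Qbar$ at which $L_H$ has finite local degree.

\begin{definition} Let $X^0(H) \subseteq X(H)$ be the subspace of elements that
vanish on the decomposition group in $H$ of every $x \in \Sigma(H)$.
\end{definition}

\begin{lemma}\label{lem:orth} Let $\kappa/\Q_p$ be finite, let
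$f: G_\kappa \to G_{L,S}$ be cyclotomic, and let $H$ be the image of $G_\kappa$ in
$P$. Then
$$\dim X^0(H) + \dim X(H) \le [\kappa:\Q_p] + 2.$$
\end{lemma}

\begin{proof} Fix a primitive $p$-th root of unity, which lies in both $L$ and
$\kappa$, and so identify $\F_p$ with $\mu_p$. The $\Z_p$-valued elements of
$X^0(H)$ and of $X(H)$ span these spaces, and they form saturated submodules of
$\Hom(G_\kappa,\Z_p)$. Their reductions are thus subspaces of $H^1(G_\kappa,\F_p)$
of the same dimensions. By local duality, it suffices to show that these two
subspaces are orthogonal. So let $c \in X^0(H)$ and $c' \in X(H)$ be
$\Z_p$-valued, and let $\xi \in H^2(\Gal(L_S/L_H),\mu_p)$ be the cup product of
their reductions. We must show that $f^*\xi = 0$.

The class $\xi$ is locally trivial at every place $x|p$. If $x \in \Sigma(H)$,
this is because $c$ vanishes there. Otherwise the local degree of $L_H$ at $x$ is
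divisible by $p^\infty$, and the local Brauer group has no $p$-torsion.

Choose a finite subextension of $L_H/L$ and a class over it that restricts to
$\xi$. For each larger finite subextension $M$, let
$\xi_M \in H^2(G_{M,S},\mu_p)$ be the restriction of this class. The sets of
places above $p$ at which $\xi_M$ is non-trivial form an inverse system of finite
sets with empty limit. So one of them is empty, and we fix such an $M$. Kummer
theory gives exact sequences
$$0 \to \Pic(\OL_M[1/p])/p^i \to H^2(G_{M,S},\mu_{p^i}) \to
\bigoplus_{x|p} \Br(M_x)$$
(see~\cite[\S 8.3]{NSW}; note that $M$ is totally complex). Thus $\xi_M$ is the
image of an ideal class. This ideal class has finite order, and so defines a
torsion element of $\varprojlim_i H^2(G_{M,S},\mu_{p^i})$ lifting $\xi_M$. Since
$f$ is cyclotomic, this element pulls back to a torsion element of
$\varprojlim_i H^2(G_\kappa,\mu_{p^i}) = \Z_p$, which is zero. Hence $f^*\xi = 0$.
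\end{proof}

\subsection{Comparing two towers}

\begin{proposition}\label{prop:compare} Assume $\mathbf{L}_p$. Suppose that
$\mu_{2p} \subset L$, and let $\phi: G_K \to G_{L,S}$ be a cyclotomic surjection.
Let $A$ be the maximal torsion-free abelian quotient of $P$, and let
$\pi: G_K \to A$ be induced by $\phi$. Suppose that $\pi$ is primitive, and that
$\pi(D_v)$ is not open for any $v|p$. Then there is a $\gamma \in G_\Q$ such that
$\phi^* c = \gamma c$ for all $c \in X(G_L)$.
\end{proposition}

\begin{proof} Suppose that there is none. We have $X(G_L) = X(A)$. By
Lemma~\ref{lem:mackey}, the representations $V'_\chi = V_{L,\chi}$ satisfy the two
hypotheses of Proposition~\ref{prop:generic}. Note that $\mu_{2p} \subset K$, so
$r_1 + r_2 = d/2$. The cyclotomic character factors through $A$, so
$e_{v,m} \to \infty$ for every $v|p$.

Let $H_{v,m}$ be the image of $D_{v,m}$ in $P$. The group $D_v/D_{v,m}$ acts on
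$X(H_{v,m})$ and preserves $X^0(H_{v,m})$. Let $T^0_{v,\psi} \subseteq T_{v,\psi}$
be the $\psi$-eigenspaces of these two spaces. By the local Euler characteristic
formula, $\dim T_{v,\psi} \le d_v+1$.

An element of $T_{v,\psi}$ can be pulled back in two ways. Pulling back to
$D_{v,m}$ gives the map $\alpha_v: T_{v,\psi} \to E^{d_v}$. Pulling back along
$G_L \to P$ gives a homomorphism on an open subgroup of the decomposition group of
each $x \in \Sigma(H_{v,m})$, and this homomorphism has coordinates. These
coordinates, for all such $x$, are linear forms on $T_{v,\psi}$ whose common
kernel is $T^0_{v,\psi}$. Put $s_{v,\psi} = \dim T_{v,\psi}/T^0_{v,\psi}$, and
choose $s_{v,\psi}$ of them that have the same common kernel. They define a map
$$\beta_{v,\psi}: T_{v,\psi} \longrightarrow E^{s_{v,\psi}}.$$
Let $C_m$ be generated over $\Qbar$ by the entries of bases for the images of all
the maps $(\alpha_v,\beta_{v,\psi})$. Its transcendence degree is
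$O(\sum_v e_{v,m}) = O(p^{(r-1)m})$, where $r$ is the rank of $A$.

Let $\chi \in \Ahat_m$ be non-trivial, and put $h_\chi = \dim \X(L,\chi)$. By
Lemma~\ref{lem:matrix}, we have $h_\chi \ge 1$. An element $y \in \X(L,\chi)$ is a
homomorphism on the kernel of $P \to A/p^mA$, and it restricts on $H_{v,m}$ to an
element $y_v \in T_{v,\chi_v}$. Put
\begin{align*}
B_\chi &= \big\{ (\beta_{v,\chi_v}(y_v))_v \ : \ y \in \X(L,\chi) \big\}, \\
Z_\chi &= \big\{ (\alpha_v(t_v))_v \ : \ t_v \in T_{v,\chi_v}, \
(\beta_{v,\chi_v}(t_v))_v \in B_\chi \big\} \subseteq E^d.
\end{align*}
(For $\chi = 1$ we may take $Z_\chi = 0$.) The entries of $\beta_{v,\chi_v}(y_v)$
are coordinates of $y$ itself. By part three of Lemma~\ref{lem:matrix}, the space
$B_\chi$ is defined over $\Lg(V_{L,\chi})$. Hence $Z_\chi$ is defined over
$C_m \Lg(V_{L,\chi})$. Now $W_\chi \cap Z_\chi$ contains
$\alpha(\phi^*\X(L,\chi))$, which has dimension $h_\chi$. So
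Proposition~\ref{prop:generic} gives
$$\dim Z_\chi \ge h_\chi + d/2 \quad \text{for almost all } \chi.$$

In the other direction, $\dim B_\chi$ is at most $h_\chi$ and at most
$\sum_v s_{v,\chi_v}$, and so is at most their mean. Therefore
$$\dim Z_\chi \le \dim B_\chi + \sum_{v|p} \dim T^0_{v,\chi_v}
\le \frac{h_\chi}{2} +
\frac{1}{2}\sum_{v|p} \big(\dim T^0_{v,\chi_v} + \dim T_{v,\chi_v}\big).$$
Combining the two bounds, we find that for almost all $\chi$,
$$\sum_{v|p} \big(\dim T^0_{v,\chi_v} + \dim T_{v,\chi_v}\big)
\ge d + h_\chi \ge d+1.$$
But by Lemma~\ref{lem:orth}, applied to each $D_{v,m}$, the mean of the left-hand
side over $\Ahat_m$ is at most $\sum_v (d_v + 2/e_{v,m}) = d + o(1)$. This is a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hom}}

After enlarging $L$ inside $L_T$, we may assume that $\phi$ maps onto
$Q = G_{L,T}$. For an open normal subgroup $U$ with fixed field $L_U$, we have
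$X(U) = X(G_{L_U})$. Let $\X_Q \subset \X$ be the union of these spaces. By
Lemma~\ref{lem:stab}, the group $Q/U$ acts faithfully on $X(U)$ for small $U$, and
the stabilizer of $\X_Q$ is $\Gal(\Qbar/L_T)$.

Let $N$ and $\phi_0: G_{K_0} \to Q$ be as in Lemma~\ref{lem:descent}. We claim
that $\phi_0$ is cyclotomic. The map $\phi$ is cyclotomic, since
$\mu_{p^\infty} \subset k_\infty$. Our hypothesis also gives $\phi^* c = c$ for
all $c \in X(G_k)$. So $N$ fixes $X(G_k)$, and $N \subseteq G_k$ by
Lemma~\ref{lem:stab}. On $G_k$, the cyclotomic character takes values in the
torsion-free group $1+2p\Z_p$. It is trivial on the open subgroup $\ker \phi$ of
$N$, and hence on $N$. Since $G_{K_0} = G_K N$, the claim follows.

By Lemma~\ref{lem:notopen}, no decomposition group of $G_{K_0}$ above $p$ has open
image in $Q$. By~(\ref{eq:dim}), the rank hypothesis of Lemma~\ref{lem:small}
holds. So, for all sufficiently small $U$, Lemmas~\ref{lem:descent}
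and~\ref{lem:small} show that the composite
$$\phi_0^{-1}(U) \longrightarrow U \longrightarrow G_{L_U,S}$$
satisfies the hypotheses of Proposition~\ref{prop:compare}. Hence the set of
$\gamma \in G_\Q$ such that $\phi^* c = \gamma c$ for all $c \in X(U)$ is
non-empty. These sets are closed and decrease with $U$. By compactness, there is a
$\gamma$ such that
\begin{equation}\label{eq:gamma}
\phi^* c = \gamma c \quad \text{for all } c \in \X_Q.
\end{equation}

Let $g \in G_K$, and let $g' \in G_L$ lift $\phi(g)$. For $c \in \X_Q$ we have
$g \phi^* c = \phi^*(g'c)$, and so $g\gamma c = \gamma g' c$. Thus $g\gamma$ and
$\gamma g'$ agree on $L_T$, and $j = \gamma|_{L_T}$ has the required property.
Conversely, if $j$ has this property, then any extension $\gamma$ of $j$ to
$\Qbar$ satisfies~(\ref{eq:gamma}). This determines $\gamma$ modulo the stabilizer
of $\X_Q$, so $j$ is unique. \qed

\section{Complements}\label{sec:comp}

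\subsection{Finite groups with prescribed ramification}

Every finite $2$-group with two generators is the Galois group of an extension of
$\Q(i)$ unramified outside $2$. No base field has the analogous property for the
pair of primes $2$ and $\ell$.

\begin{corollary} Assume $\mathbf{L}_2$. Let $S$ be a finite set of places of a
number field $K$, and let $\ell$ be an odd prime. Then some group of order
$2^a\ell^b$ with two generators is not a quotient of $G_{K,S}$.
\end{corollary}

\begin{proof} Let $\Phi$ be the free pro-$\{2,\ell\}$ group of rank two. For each
finite quotient $\Gamma$ of $\Phi$, the set of surjections $G_{K,S} \to \Gamma$ is
finite by the Hermite--Minkowski theorem. If all these sets were non-empty, their
inverse limit would give a surjection $G_{K,S} \to \Phi$, contrary to
Theorem~\ref{thm:main}.
\end{proof}

\subsection{Morphisms of arithmetic curves}\label{sub:curves}

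In Theorem~\ref{thm:hom}, the relation $g \circ j = j \circ \phi(g)$ shows that
$j(L) \subseteq K$. Suppose that $\phi$ factors through $G_{K,S}$ for a set $S$ of
places of $K$. The same relation then shows that $j(L_T) \subseteq K_S$. The field
$L_T$ contains all $p$-power roots of the $T$-units of $L$, so every finite place
in $T$ has infinite ramification index in $L_T$. Hence $S$ contains all the places
of $K$ lying above the finite places in $j(T)$. Thus $j$ defines a morphism
$$\Spec \OL_{K,S} \longrightarrow \Spec \OL_{L,T}$$
which induces $\phi$ on fundamental groups.

\subsection{Remaining questions}

For odd $p$, the second case of Theorem~\ref{thm:prop} leaves room for free
quotients over fields whose $p$-adic completions do not contain $\mu_p$. For this
reason we do not know whether the free pro-$\{3,5\}$ group of rank two is a Galois
group over some number field.

We also do not know whether the condition on $k_\infty$ can be removed from
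Theorem~\ref{thm:hom}. It is used only to show that the descended homomorphism
$\phi_0$ is cyclotomic, but the proof of Lemma~\ref{lem:orth} depends on that
property.

\end{document}
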